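\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\providecommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Arbitrary weak order with space-time white noise]{Simulation of SPDEs with multiplicative space-time white noise by weighted splitting schemes of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct fully discrete weak approximation schemes of arbitrary order for semilinear equations with smooth Lipschitz coefficients that are driven by multiplicative space-time white noise. The class contains the stochastic heat and wave equations, as well as HJM models with infinitely many factors and non-differentiable forward curves. Expectations are computed with root mean square error $\epsilon$ at cost $\mathcal{O}(\epsilon^{-2-\delta})$ for every $\delta>0$. For the stochastic heat equation, multilevel Monte Carlo with the standard schemes gives the exponent $4$, and the exponent $2$ cannot be lowered for general payoffs. The schemes are explicit, use no spatial mesh and no derivatives of the coefficients, and attach to every path a signed weight with bounded second moment.
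\end{abstract}

\section{Introduction}

In the theory of Heath, Jarrow and Morton \cite{HJM}, the forward rate curve solves a stochastic partial differential equation (SPDE). D\"orsek and Teichmann \cite{DT} showed that high-order splitting schemes carry over to this equation and are fast enough for calibration. They need finitely many driving Brownian motions, and curves that become smoother as the order grows. Both requirements fail for random field models of the term structure \cite{Kennedy,Goldstein} and for the parabolic model of \cite{Cont}. They fail in general for equations driven by space-time white noise, a case which \cite{DT} leaves aside. The prototype is
\begin{equation}\label{eq:she}
\partial_t u=\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad (t,x)\in(0,1]\times[0,1].
\end{equation}
The cost of computing expectations for this equation is governed by two errors.

\subsection{Discretization error}
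The standard schemes for \eqref{eq:she}, with spatial mesh $\ell$ and time step $\ell^2$, need about $\ell^{-3}$ operations per path. Their strong error is of order $\ell^{1/2}$, and this cannot be improved by schemes using the same information on the noise \cite{DG}. Their weak error is of order almost $\ell$. This was established under increasingly general hypotheses on $\sigma$ in \cite{Debussche,CJK,JKu,BD}, and it is essentially sharp for these schemes. In terms of the work per path, the weak order is thus $1/3$, however smooth the coefficients and the payoff are. For finite-dimensional equations with smooth data, every order is available.

\subsection{Integration error}
With these rates, plain Monte Carlo reaches accuracy $\epsilon$ at cost about $\epsilon^{-5}$. In the multilevel method \cite{Giles,BLS}, the variance of a level is of order $\ell$ and its cost of order $\ell^{-3}$, which leads to about $\epsilon^{-4}$. Both are far from the cost $\epsilon^{-2}$ of averaging a random variable that can be sampled exactly.

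\bigskip

We show that white noise is no obstruction to high order. For every $s$, Theorem~\ref{thm:main} provides an estimator with bias $\mathcal{O}(n^{-s})$, bounded variance and cost $\mathcal{O}(n^{\gamma})$, \emph{where $\gamma$ does not depend on $s$}. Plain Monte Carlo then has complexity $\mathcal{O}(\epsilon^{-2-\gamma/s})$. The theorem holds for mild equations with an arbitrary square integrable power singularity in time, and it assumes no smoothness in space.

The scheme alternates between the exact linear flow and Euler steps at random points of space-time. We cut the time interval into $n$ blocks and expand the effect of one block in its noise variances, around zero noise. If the expansion is ordered in time, only the gaps between consecutive terms enter the estimates, and the singularity is integrable. A randomly sampled Euler scheme reproduces almost all terms of this expansion exactly. The remaining terms are produced by finite differences in the noise variances. They are so rare that they can be inserted with signed weights at a cost of $1+\mathcal{O}(1/n)$ per block in the second moment. Finally, a first derivative in a variance is linear in the spatial intensity of the noise, so space can be sampled at random with negligible bias.

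We compare this with earlier work. Order barriers for white noise have been overcome for additive noise \cite{JKl,DGK}. Taylor expansions of arbitrary order for SPDEs are developed in \cite{JKbook}, but they contain iterated integrals that cannot be sampled in general. For Volterra equations with finitely many Brownian motions, see \cite{FZ,DYJ}. We are not aware of an earlier method of arbitrary order, or with complexity exponent close to $2$, for \eqref{eq:she} with general nonlinear $\sigma$.

Several of our ingredients are borrowed. The closest construction is that of Alfonsi and Bally \cite{AB}, who reach any order for semigroups by signed combinations of schemes on random grids. Signed corrections at random times also underlie the unbiased methods of \cite{BK,HTT}. Compensating the error of each step by a signed mixture of total variation close to one is known from quantum simulation \cite{TBG,ZSJZ}. Randomized time steps for SPDEs appear in \cite{KW}, and our spatial sampling uses the multiple importance sampling of \cite{VG}. We do not treat quasi-Monte Carlo integration, for which we refer to \cite{ODY} in the case of additive noise.

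\section{Layered schemes and analysis of stochastic partial differential equations}

\subsection{The equation and its layered approximations}
Let $(D,\pi)$ be a standard Borel probability space, and let $W$ be a white noise on $[0,1]\times D$ with intensity $\dd t\,\pi(\dd y)$. We consider the $\R^N$-valued random field
\begin{equation}\label{eq:spde}
\begin{split}
U(t,x)=U^0(t,x)&+\int_0^t\!\int_D b\bigl(t-t',x,y,U(t',y)\bigr)\,\pi(\dd y)\,\dd t'\\
&+\int_0^t\!\int_D\sigma\bigl(t-t',x,y,U(t',y)\bigr)\,W(\dd t',\dd y).
\end{split}
\end{equation}
The Green function is part of the coefficients. We write $c=(b,\sigma)$, fix $x_1,\dots,x_J\in D$, and want to compute $\E f(O)$ for $O:=(U(1,x_1),\dots,U(1,x_J))$. All data are Borel measurable. We assume that there are $a\in[0,1)$, $A\ge0$, $\beta\in(0,1-a)$ and constants $C_k$ with the following properties.
\begin{enumerate}
\item[(H1)] For $r\in(0,1]$ and $x\in D$, a probability density $q(r,x,\cdot)$ with respect to $\pi$ is given, and $q(r,x,y)\le C_0r^{-A}$.
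\item[(H2)] The function $c(r,x,y,u)$ is smooth in $u$, and
\[
|c|^2\le C_0r^{-a}q(r,x,y)(1+|u|)^2,\qquad |D_u^kc|^2\le C_kr^{-a}q(r,x,y),\quad k\ge1.
\]
\item[(H3)] $U^0$ is bounded, $|U^0(t,x)-U^0(t',x)|^2\le C_0|t-t'|^\beta$, and for $0<r<r'\le1$,
\[
\int_D\sup_u\frac{|c(r',x,y,u)-c(r,x,y,u)|^2}{(1+|u|)^2}\,\pi(\dd y)\le C_0(r'-r)^\beta r^{-a-\beta}.
\]
\item[(H4)] $f$ is smooth, and $f$ and each of its derivatives grow at most polynomially. If the first bound in (H2) holds without the factor $(1+|u|)^2$, exponential growth is allowed.
\end{enumerate}
The usual Picard iteration \cite[Chapter~3]{Walsh} gives a unique predictable solution with moments bounded uniformly in $(t,x)$.

We measure cost in the real number model. One unit is charged for an arithmetic operation or elementary function, for an evaluation of $U^0$, $c$, $q$ or $f$, and for a sample from the uniform law, the Gaussian law, $\pi$ or $q(r,x,\cdot)\pi$.

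Let $n$ be an integer and $L$ a multiple of $n$. Set
\[
\tau:=1/n,\qquad \vartheta:=\tau^{1-a},\qquad \Delta:=1/L,\qquad t_i:=i\Delta .
\]
We cut $\{0,\dots,L-1\}$ into $n$ consecutive \emph{blocks} of equal size. The \emph{end} of a block $B$ is $e(B):=\max B+1$.

\begin{definition}
A \emph{plan} consists of a set $\cA\subset\{0,\dots,L-1\}$ and, for each $i\in\cA$, a \emph{layer}, that is, a mass $m_i\ge0$ and a finite measure $\pi_i$ on $D$. A layer is of one of two kinds. In a \emph{discrete} layer, $\pi_i$ is given by finitely many weighted points, called its \emph{nodes}. Otherwise $\pi_i\le\pi$, and all points of $D$ are nodes. The nodes of the index $L$ are $x_1,\dots,x_J$.

With independent white noises $\xi_i$ of intensity $\pi_i$, define
\begin{equation}\label{eq:rec}
\begin{split}
U_j(x)=U^0(t_j,x)+\sum_{i\in\cA,\,i<j}\Bigl\{&m_i\int b\bigl(t_j-t_i,x,y,U_i(y)\bigr)\pi_i(\dd y)\\
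&+\sqrt{m_i}\int\sigma\bigl(t_j-t_i,x,y,U_i(y)\bigr)\xi_i(\dd y)\Bigr\}.
\end{split}
\end{equation}
The \emph{output} of the plan is $F:=f(U_L(x_1),\dots,U_L(x_J))$, and its \emph{value} is $\Psi:=\E F$.
\end{definition}

This is a splitting scheme. The linear flow is solved exactly, and at time $t_i$ the solution receives an Euler step of length $m_i$. If all layers are discrete and there are $P$ nodes in total, then $F$ is sampled with $\mathcal{O}(P^2)$ operations.

The \emph{reference plan} has a layer at every index, with $m_i=\Delta$ and $\pi_i=\pi$. It is the exponential Euler scheme. We use it only in the analysis, so $L$ may be very large.

\begin{definition}
The layer $i$ is \emph{good} if
\begin{equation}\label{eq:good}
\pi_i(D)\le3\qquad\text{and}\qquad\int q(t_j-t_i,x,y)\,\pi_i(\dd y)\le3
\end{equation}
for all $j\in\cA\cup\{L\}$ with $j>i$ and all nodes $x$ of $j$. Fix a constant $R\ge1/(1-a)$. A plan is \emph{tame} if all its layers are good and, for every block $B$,
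\begin{equation}\label{eq:tame}
\sum_{i\in\cA\cap B,\,i<j}m_i(t_j-t_i)^{-a}\le R\vartheta\qquad\text{for all }j\in(\cA\cap B)\cup\{e(B)\}.
\end{equation}
For $i\in\cA\cap B$, the \emph{gap} $g_i$ is the time from $t_i$ to the next $t_j$ with $j\in(\cA\cap B)\cup\{e(B)\}$.
\end{definition}

A layer with $\pi_i\le\pi$ is always good, and the reference plan is tame. Deleting layers or decreasing masses preserves tameness.

Constants $C$ and $n_0$ may depend on the data, on $R$ and on the order of the scheme. They never depend on $n$, $L$ or the plan. All estimates are asserted for $n\ge n_0$.

\subsection{Dependence on the masses}

\begin{lemma}\label{lem:gronwall}
In a tame plan, $\sum_im_i\le R$ and $\sum_{i<j}m_i(t_j-t_i)^{-a}\le C$ for $j\in\cA\cup\{L\}$. If nonnegative numbers satisfy
\[
v_j\le v+C'\sum_{i\in\cA,\,i<j}m_i(t_j-t_i)^{-a}v_i,\qquad j\in\cA\cup\{L\},
\]
then $v_j\le Cv$. Here $C$ and $n_0$ also depend on $C'$.
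\end{lemma}
\begin{proof}
By \eqref{eq:tame} with $j=e(B)$, every block has total mass at most $R\tau$. Fix $j$. The block of $j$ and the preceding block each contribute at most $R\vartheta$ to $\sum_{i<j}m_i(t_j-t_i)^{-a}$. The $l$th block before these contributes at most $R\tau(l\tau)^{-a}$. Hence, for $r\in[\tau,1]$, the terms with $t_j-t_i\le r$ sum to at most $R'r^{1-a}$, where $R':=R(2+1/(1-a))$.

Choose $r$ with $C'R'r^{1-a}\le1/4$, then $\lambda$ with $C'R'e^{-\lambda r}\le1/4$, and let $n\ge1/r$. The maximum $v^*$ of $e^{-\lambda t_j}v_j$ then satisfies $v^*\le v+v^*/2$.
\end{proof}

We now regard $\Psi$ as a function of the masses, keeping $\cA$ and the $\pi_i$ fixed. The next estimate is the only analytic input of the construction.

\begin{proposition}\label{prop:der}
The function $\Psi$ is smooth on $[0,\infty)^{\cA}$. For every tame plan and every multi-index $\alpha$ on $\cA$ with $|\alpha|\le k$,
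\[
\E F^2\le C,\qquad|\partial^\alpha\Psi(m)|\le C\prod_{i}g_i^{-a\alpha_i}.
\]
The second constant is linear in the growth constants of the derivatives of $f$ of order at most $2k$.
\end{proposition}
\begin{proof}
In \eqref{eq:rec}, replace $\sqrt{m_i}$ by $\theta_i\in\R$ and $m_i$ by $\theta_i^2$. For a fixed plan, the factors $r^{-a}q$ that occur are bounded. Induction over the layers therefore shows that $\theta\mapsto U_j(x)$ is smooth in every $L^p$, with derivatives bounded uniformly in $x\in D$ and locally uniformly in $\theta$.

We need bounds that are uniform over tame plans. For a field $V$ on a layer, let $\|V\|_p$ be the supremum of $\|V(y)\|_{L^p}$ over its nodes, where $p\ge2$. Let $x$ be a node of $j\in\cA\cup\{L\}$. For $i<j$, let $H_i$ be determined by the noises before $i$, with
\[
|H_i(y)|\le(t_j-t_i)^{-a/2}q(t_j-t_i,x,y)^{1/2}V_i(y).
\]
Given the past, $\int H_i\,\dd\xi_i$ is centred Gaussian. Minkowski's inequality and \eqref{eq:good} give
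\begin{equation}\label{eq:one}
\Bigl\|\int H_i\,\dd\xi_i\Bigr\|_{L^p}+\Bigl\|\int H_i\,\dd\pi_i\Bigr\|_{L^p}\le C(t_j-t_i)^{-a/2}\|V_i\|_p .
\end{equation}
By Burkholder's inequality, and by the Cauchy-Schwarz inequality with $\sum m_i\le R$,
\begin{equation}\label{eq:sum}
\Bigl\|\sum_{i<j}\theta_i\int H_i\,\dd\xi_i\Bigr\|_{L^p}^2+\Bigl\|\sum_{i<j}m_i\int H_i\,\dd\pi_i\Bigr\|_{L^p}^2\le C\sum_{i<j}\frac{m_i\|V_i\|_p^2}{(t_j-t_i)^{a}} .
\end{equation}

Put $w_\eta:=\prod_ig_i^{-a\eta_i/2}$. We claim that for all multi-indices $\eta$ and all $p\ge2$,
\begin{equation}\label{eq:claim}
\|\partial_\theta^\eta U_j\|_p\le Cw_\eta,\qquad j\in\cA\cup\{L\},
\end{equation}
with $C$ and $n_0$ depending on $|\eta|$ and $p$. For $\eta=0$, this follows from (H2), \eqref{eq:sum} and Lemma~\ref{lem:gronwall}.

Let $|\eta|\ge1$ and assume the claim for lower orders. Note that $w_{\eta'+\eta''}=w_{\eta'}w_{\eta''}$. By the Fa\`a di Bruno formula, (H2) and H\"older's inequality, for $\eta'\le\eta$,
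\[
\bigl|\partial_\theta^{\eta'}[c(r,x,y,U_i(y))]\bigr|\le r^{-a/2}q(r,x,y)^{1/2}V_i(y).
\]
Here $\|V_i\|_p\le Cw_{\eta'}$ if $\eta'\neq\eta$, and $\|V_i\|_p\le C(w_\eta+\|\partial_\theta^\eta U_i\|_p)$ if $\eta'=\eta$.

Differentiate \eqref{eq:rec} by the Leibniz rule. In at most $3|\eta|$ terms, one or two derivatives fall on a prefactor $\theta_i$ or $\theta_i^2$. We have $|\theta_i|\le C$, $g_i\le1$ and $t_j-t_i\ge g_i$. So \eqref{eq:one} bounds each such term by $Cg_i^{-a/2}w_{\eta'}\le Cw_\eta$, where $\eta'$ is $\eta$ with its $i$th entry lowered by one or two. The other terms are estimated by \eqref{eq:sum}. This yields
\[
\|\partial_\theta^\eta U_j\|_p^2\le Cw_\eta^2+C\sum_{i<j}m_i(t_j-t_i)^{-a}\|\partial_\theta^\eta U_i\|_p^2,
\]
and Lemma~\ref{lem:gronwall} proves \eqref{eq:claim}.

By (H4) and the chain rule, $\E F^2\le C$ and $|\partial_\theta^\eta\E F|\le Cw_\eta$. In the exponential case of (H4), we use here that $U_j(x)$ is a bounded term plus a conditionally Gaussian martingale whose total conditional variance is at most $C$. Its exponential moments are thus uniformly bounded.

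Finally, $\E F$ is even in each $\theta_i$, because $\xi_i$ is symmetric. For a smooth even function $\psi$,
\begin{equation}\label{eq:whitney}
\frac{1}{2\theta}\psi'(\theta)=\frac12\int_0^1\psi''(z\theta)\,\dd z,
\end{equation}
and the right-hand side is again smooth and even. Since $\partial_{m_i}=(2\theta_i)^{-1}\partial_{\theta_i}$, iteration shows that $\Psi$ is smooth in $m$. It also shows that $|\partial^\alpha\Psi(m)|$ is at most the supremum of $|\partial_\theta^{2\alpha}\E F|$ over $\theta_i^2\le m_i$. All these plans are tame, so the bound is $Cw_{2\alpha}$.
\end{proof}

\begin{lemma}\label{lem:linear}
Suppose that $m_i=0$, $\alpha_i=1$, and that all layers after $i$ are discrete. Then $\partial^\alpha\Psi(m)=\int\chi\,\dd\pi_i$ for a bounded measurable function $\chi$ that does not depend on $\pi_i$.
\end{lemma}
\begin{proof}
Only finitely many nodes come after $i$. Integrating out the later noises gives
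\[
\Psi=\E\,\Phi\Bigl(V+m_i\int b_y\,\pi_i(\dd y)+\sqrt{m_i}\int\sigma_y\,\xi_i(\dd y)\Bigr).
\]
Here $\Phi$ is a smooth function of finitely many variables with the growth in (H4). The vectors $V$, $b_y$ and $\sigma_y$ are indexed by the later nodes and are determined by the layers before $i$. Hence
\[
\partial_{m_i}\Psi\big|_{m_i=0}=\int\E\bigl[D\Phi(V)b_y+\tfrac12D^2\Phi(V)(\sigma_y,\sigma_y)\bigr]\,\pi_i(\dd y).
\]
The integrand does not depend on $\pi_i$. By the first paragraph of the preceding proof and \eqref{eq:whitney}, its derivatives in the other masses are bounded uniformly in $y$. We may thus differentiate under the integral.
\end{proof}

For a multi-index $\alpha$ supported in a block $B$, let $g_i(\alpha)$ be the time from $t_i$ to the next $t_j$ with $j\in\supp\alpha\cup\{e(B)\}$. Put
\[
G_\alpha:=\prod_{i\in\supp\alpha}g_i(\alpha)^{-a\alpha_i}.
\]

\begin{corollary}\label{cor:taylor}
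Take a tame plan and a block $B$. Let $m$ denote the masses in $B$, and let $\phi$ be the value as a function of these masses. Then, for every $K$ and $k\le K+1$,
\begin{gather}
\sum_{|\alpha|=k}m^\alpha G_\alpha\le(2R\vartheta)^k,\qquad|\partial^\alpha\phi(0)|\le CG_\alpha\quad\text{for }|\alpha|\le K,\label{eq:G}\\
\Bigl|\phi(m)-\sum_{|\alpha|\le K}\frac{m^\alpha}{\alpha!}\partial^\alpha\phi(0)\Bigr|\le C\vartheta^{K+1}.\label{eq:taylor}
\end{gather}
\end{corollary}
\begin{proof}
Fix the ordered list of nonzero entries of $\alpha$; there are at most $2^k$ such lists. Sum over their positions, beginning with the earliest. By \eqref{eq:tame}, an entry $l$ contributes a factor of at most $(R\vartheta)^l$. This proves the first estimate.

Let $0\le m'\le m$ vanish at all indices greater than $\min\supp\alpha$. In computing $\partial^\alpha\phi(m')$, we may delete the layers of $B$ that come after $\min\supp\alpha$ and are not in $\supp\alpha$. The gaps on $\supp\alpha$ then become $g_i(\alpha)$, so Proposition~\ref{prop:der} gives $|\partial^\alpha\phi(m')|\le CG_\alpha$. This contains the second estimate. By Lemma~\ref{lem:ordered}, only such points $m'$ occur in the Taylor remainder, and \eqref{eq:taylor} follows.
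\end{proof}

\section{The rate of convergence of weighted splitting schemes}

Fix the desired order $s\ge1$, and set
\begin{gather*}
K:=\Bigl\lceil\frac{s+1}{1-a}\Bigr\rceil,\qquad R:=K^2+\frac{2}{1-a},\qquad \nu:=\Bigl\lceil\frac{3}{1-a}\Bigr\rceil,\\
h:=n^{-1-\nu},\qquad r_0:=n^{-3-\nu},\qquad M:=n^{1+\lceil A(\nu+3)\rceil},\qquad\kappa:=\lceil\log^2n\rceil .
\end{gather*}
Let $L:=n^{\varrho}$ with $\varrho:=\max\{\nu+3,\lceil2(s+1)/\beta\rceil\}$. Note that $h$, $r_0$ and $M$ do not depend on $s$, and that
\begin{equation}\label{eq:param}
(h/\tau)^{1-a}\le n^{-3},\qquad hr_0^{-a}\le\vartheta/n,\qquad r_0/h=n^{-2}.
\end{equation}
We divide time into \emph{cells} $[lh,(l+1)h)$, and call $[(l+1)h-r_0,(l+1)h)$ the \emph{margin} of the cell. The scheme has the following components.

\begin{description}
\item[Basic block] In each cell of the block, independently, draw a grid time $t_i$ uniformly. Unless it lies in the margin, put a layer of mass $h$ there. Call the resulting random vector of masses $\mu$.

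Let $\alpha$ have $k$ points in its support. If these lie in distinct cells and outside the margins, then $\E\mu^\alpha=\Delta^kh^{|\alpha|-k}$. Otherwise $\E\mu^\alpha=0$. We define the \emph{defect}
\[
e_\alpha:=\Delta^{|\alpha|}-\E\mu^\alpha .
\]

\item[Correction block] Draw $k$ uniformly from $\{1,\dots,K\}$. For $l=1,\dots,k$, draw independently a multiplicity $k_l$ uniformly from $\{1,\dots,K\}$, a level $z_l$ uniformly from $\{0,\dots,K\}$, and a step $j_l\in\{1,\dots,\tau/\Delta\}$ with probabilities
\[
p_j:=(\Delta/\tau)^{1-a}\bigl(j^{1-a}-(j-1)^{1-a}\bigr).
\]
Such a step is obtained as $\lceil(\tau/\Delta)V^{1/(1-a)}\rceil$ with $V$ uniform on $(0,1)$. Put $i_l:=e(B)-j_1-\dots-j_l$.

If $i_k\notin B$ or $k_1+\dots+k_k>K$, leave the block empty and set $\omega:=0$. Otherwise, let $\alpha$ have the entry $k_l$ at $i_l$, and put $\delta_{i_l}:=\vartheta(j_l\Delta)^a$. Place a layer of mass $z_l\delta_{i_l}$ at each $i_l$, and set
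\[
\omega:=Ke_\alpha\prod_{l=1}^k\frac{K(K+1)\,\lambda_{k_l,z_l}}{p_{j_l}\,\delta_{i_l}^{k_l}} .
\]
Here $\lambda_{k,z}$ is the coefficient of $X^k$ in the Lagrange basis polynomial of the point $z$ for the interpolation points $0,\dots,K$.

\item[Spatial sampling] The measures $\pi_i$ are drawn backwards in time. Suppose that all layers after $i$ are known. Call a later node $(j,x)$ \emph{near} if $t_j-t_i\le r_0$, and put
\[
\Lambda(y):=M+\kappa\sum_{(j,x)\text{ near}}q(t_j-t_i,x,y).
\]
Draw a Poisson process $\Pi$ with intensity $\Lambda\pi$, and give each $y\in\Pi$ the weight $1/\Lambda(y)$. Accept this measure as $\pi_i$ if it satisfies \eqref{eq:good} and $\Pi$ has at most $3\int\Lambda\,\dd\pi$ points. Otherwise set $\pi_i:=0$, with no nodes.

\item[Weighted scheme] The $n$ blocks are chosen independently. With probability $1-1/n$, a block is basic and has weight $Z_B:=(1-1/n)^{-1}$. With probability $1/n$, it is a correction block and has weight $Z_B:=n\omega$. After the spatial sampling, we run \eqref{eq:rec} and return
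\[
\mathcal{E}_n:=F\prod_BZ_B .
\]
\end{description}

\begin{lemma}\label{lem:plan}
Every plan produced by the scheme is tame and has at most $P:=CMn^{1+\nu}$ nodes. Let $\varepsilon_n:=(P+2)e^{-\kappa/4}$. Given the later layers, a spatial sample is rejected with probability at most $\varepsilon_n$, and $\E\pi_i=w\pi$ with $1-\varepsilon_n\le w\le1$.
\end{lemma}
Note that $\varepsilon_n$ decays faster than every power of $1/n$.
\begin{proof}
All layers are good by construction. In a basic block, the latest term of the sum in \eqref{eq:tame} is at most $hr_0^{-a}\le\vartheta$. The other terms add up to at most $\sum_{l\le\tau/h}h(lh)^{-a}\le\vartheta/(1-a)$. In a correction block, there are at most $K$ terms, each at most $K\vartheta$. This proves tameness.

A layer has at most $3M+3\kappa\,\#\{\text{near nodes}\}$ nodes. Layers in basic blocks have no near nodes, because of the margins. Consider an increasing chain of indices in $\cA\cup\{L\}$ whose successive times differ by at most $r_0$. All members but the last lie in correction blocks. Since $(K+1)r_0<\tau$ for large $n$, they cannot cross a whole block, so the chain has at most $2K+1$ members. Moreover, the near nodes of a given layer belong to at most $2K+1$ indices. Hence a layer in a correction block has at most $CM\kappa^{2K}$ nodes. There are at most $nK$ such layers and at most $n^{1+\nu}$ layers in basic blocks, which gives the bound $P$.

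Acceptance means that $\sum_{y\in\Pi}\psi(y)\le3$ for each of the at most $P+2$ functions
\[
\psi=\frac1\Lambda,\qquad\psi=\frac{1}{\int\Lambda\,\dd\pi},\qquad\psi=\frac{q(t_j-t_i,x,\cdot)}{\Lambda},
\]
where $(j,x)$ runs over the later nodes. Each satisfies $\int\psi\Lambda\,\dd\pi=1$ and $0\le\psi\le1/\kappa$. For near nodes, the upper bound follows from the definition of $\Lambda$. For the others, $q/\Lambda\le C_0r_0^{-A}/M\le C_0/n$. Therefore
\[
\E\exp\Bigl(\kappa\sum_{y\in\Pi}\psi(y)\Bigr)=\exp\int(e^{\kappa\psi}-1)\Lambda\,\dd\pi\le e^{(e-1)\kappa},
\]
and $\sum_{y\in\Pi}\psi(y)>2$ has probability at most $e^{-(3-e)\kappa}\le e^{-\kappa/4}$.

Outside an event of probability $\varepsilon_n$, the sample is thus accepted, and it remains so if one more point is added. The Mecke formula \cite[Theorem~4.1]{LP} states that $\E\sum_{y\in\Pi}H(y,\Pi)=\int\E H(y,\Pi\cup\{y\})\Lambda(y)\pi(\dd y)$ for $H\ge0$, points being counted with multiplicity. It gives $\E\pi_i=w\pi$, where $w(y)$ is the probability that $\Pi\cup\{y\}$ is accepted.
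\end{proof}

\begin{lemma}\label{lem:weight}
We have $\E\omega^2\le Cn^{-2}$, and hence $\E Z_B^2\le1+C/n$. Moreover, with $\delta_i=\vartheta g_i(\alpha)^a$,
\[
\sum_{1\le|\alpha|\le K}|e_\alpha|\,\delta^{-\alpha}\le C .
\]
\end{lemma}
\begin{proof}
Let $\alpha$ have $k$ points in its support, with gaps $j_l\Delta$. Then
\[
\frac{\Delta}{\delta_{i_l}}=(\Delta/\tau)^{1-a}j_l^{-a}\le\min\Bigl\{\frac{p_{j_l}}{1-a},\frac1n\Bigr\}.
\]
If $\E\mu^\alpha\ne0$, all gaps exceed $r_0$, so $h/\delta_{i_l}\le1/n$ by \eqref{eq:param}. Estimating the two terms of $e_\alpha$ separately, we obtain
\[
|e_\alpha|\,\delta^{-\alpha}\le Cn^{-(|\alpha|-k)}\prod_{l=1}^kp_{j_l}.
\]
This proves the last assertion. It also shows that $|\omega|\le C$ always, and that $|\omega|\le C/n$ if some multiplicity exceeds one.

If all multiplicities equal one, then $e_\alpha=0$ unless some $j_l\Delta\le h$ or some $t_{i_l}$ lies in a margin. For each $l$, the first event has probability $(h/\tau)^{1-a}\le n^{-3}$. For the second, condition on the earlier steps, and group the values of $j_l$ into consecutive windows of length $h/\Delta$. In each window, at most a fraction $n^{-2}$ of the values leads into a margin. As $p_j$ is non-increasing, these values have total probability at most $n^{-2}$ times the probability of the preceding window. Apart from the first window, which has already been counted, this gives probability at most $n^{-2}$.

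Thus $\E\omega^2\le Cn^{-2}$. Finally, $\E Z_B^2=(1-1/n)^{-1}+n\E\omega^2$.
\end{proof}

\begin{proposition}\label{prop:block}
Fix a block $B$. Let the earlier blocks be those of the reference plan, and let the later blocks be any outcome of the scheme. Denote by $\Psi^*$ the value of the plan if $B$ is also a reference block, and by $\widehat\Psi$ its value if $B$ is drawn by the scheme. Then
\[
\bigl|\E[Z_B\widehat\Psi]-\Psi^*\bigr|\le Cn^{-s-1}.
\]
\end{proposition}
\begin{proof}
Let $\phi^*(m)$ be the value when $B$ has layers $(m_i,\pi)$ at all its indices. For $S\subset B$, let $\phi_S(m)$ be the value when $B$ has layers of mass $m_i$ at the indices $i\in S$, averaged over the spatial sampling of these layers. The sampling depends on $S$ but not on $m$. All plans used below are tame, so Proposition~\ref{prop:der} and Corollary~\ref{cor:taylor} apply to them and to their averages. For $|\alpha|\le K$, put
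\[
d_\alpha:=\partial^\alpha\phi_{\supp\alpha}(0),
\]
so that $|d_\alpha|\le CG_\alpha$. The quantities $\vartheta^{K+1}$, $\Delta^{1-a}$ and $\varepsilon_n$ are all $\mathcal{O}(n^{-s-1})$.

\emph{Step 1: the reference block.} Suppose that all nonzero entries of $\alpha$ equal one. In $\partial^\alpha\phi^*(0)$, delete the layers of $B$ outside $\supp\alpha$. Then replace the measures $\pi$ on $\supp\alpha$ by sampled ones, one at a time, starting from the last.

When layer $i$ is replaced, all later layers are discrete, and we condition on them. By Lemmas~\ref{lem:linear} and~\ref{lem:plan}, the expected derivative changes by $-\int\chi(1-w)\,\dd\pi$. This is $-\varepsilon_n$ times the same derivative for the layer measure $(1-w)\pi/\varepsilon_n\le\pi$. By \eqref{eq:G}, the change is at most $C\varepsilon_nG_\alpha$. Hence
\[
|d_\alpha-\partial^\alpha\phi^*(0)|\le C\varepsilon_nG_\alpha .
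\]

For the other $\alpha$, we only use $|d_\alpha-\partial^\alpha\phi^*(0)|\le CG_\alpha$. Lowering an entry $\alpha_i\ge2$ by one preserves the support and removes from $\Delta^{|\alpha|}G_\alpha$ a factor $\Delta g_i(\alpha)^{-a}\le\Delta^{1-a}$. By \eqref{eq:G}, the sum of $\Delta^{|\alpha|}G_\alpha$ over these $\alpha$ is therefore at most $C\Delta^{1-a}$. With \eqref{eq:taylor}, we conclude that
\begin{equation}\label{eq:s1}
\Psi^*=\sum_{|\alpha|\le K}\frac{\Delta^{|\alpha|}}{\alpha!}d_\alpha+\mathcal{O}(n^{-s-1}).
\end{equation}

\emph{Step 2: the basic block.} Fix $\mu$, let $S=\supp\mu$, and let $\supp\alpha\subset S$. Neither in $\phi_S$ nor in $\phi_{\supp\alpha}$ does a layer of $B$ have near nodes. So in both cases the layers on $\supp\alpha$ are Poisson samples of intensity $M\pi$, unless they are rejected. Using the same samples, they agree with probability at least $1-2K\varepsilon_n$. The other layers of $B$ do not affect $\partial^\alpha$ at zero mass. Hence $|\partial^\alpha\phi_S(0)-d_\alpha|\le C\varepsilon_nG_\alpha$. Applying \eqref{eq:taylor} and \eqref{eq:G}, and averaging over $\mu$, we get
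\begin{equation}\label{eq:s2}
\E\,\phi_{\supp\mu}(\mu)=\sum_{|\alpha|\le K}\frac{\E\mu^\alpha}{\alpha!}d_\alpha+\mathcal{O}(n^{-s-1}).
\end{equation}

\emph{Step 3: the correction block.} Fix $\alpha$ with $1\le|\alpha|\le K$ and support $S$. For $z\in[0,K]^S$, let $\psi_\alpha(z):=\phi_S((z_i\delta_i)_{i\in S})$. As $\delta_ig_i(\alpha)^{-a}=\vartheta$, Proposition~\ref{prop:der} bounds the derivatives of $\psi_\alpha$ of order $K+1$ by $C\vartheta^{K+1}$. The functional
\[
\mathcal{D}_\alpha\psi:=\sum_{z\in\{0,\dots,K\}^S}\psi(z)\prod_{i\in S}\lambda_{\alpha_i,z_i}
\]
returns the coefficient of $z^\alpha$ when $\psi$ is a polynomial of degree at most $K$. By Taylor's theorem,
\[
\mathcal{D}_\alpha\psi_\alpha=\frac{\delta^\alpha}{\alpha!}d_\alpha+\mathcal{O}(\vartheta^{K+1}).
\]
Every such $\alpha$ arises from exactly one choice of $k$, $(j_l)$ and $(k_l)$. By the definition of $\omega$, by Lemma~\ref{lem:weight}, and since $e_0=0$, a correction block satisfies
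\begin{equation}\label{eq:s3}
\E[\omega\widehat\Psi]=\sum_{1\le|\alpha|\le K}e_\alpha\delta^{-\alpha}\mathcal{D}_\alpha\psi_\alpha=\sum_{|\alpha|\le K}\frac{e_\alpha}{\alpha!}d_\alpha+\mathcal{O}(n^{-s-1}).
\end{equation}

By the choice of $Z_B$, the expectation $\E[Z_B\widehat\Psi]$ is the sum of \eqref{eq:s2} and \eqref{eq:s3}. Since $\E\mu^\alpha+e_\alpha=\Delta^{|\alpha|}$, comparison with \eqref{eq:s1} proves the claim.
\end{proof}

We arrive at our main result.

\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H4)}, and let
\[
\gamma:=2\bigl(\nu+2+\lceil A(\nu+3)\rceil\bigr),\qquad\nu=\lceil3/(1-a)\rceil .
\]
For every $s\ge1$ there are $C$ and $n_0$ such that, for $n\ge n_0$,
\[
\bigl|\E\,\mathcal{E}_n-\E f(O)\bigr|\le Cn^{-s},\qquad\E\,\mathcal{E}_n^2\le C,
\]
and every sample of $\mathcal{E}_n$ costs at most $Cn^\gamma$ operations. The constant in the first estimate is linear in the growth constants of the derivatives of $f$ of order at most $2K+2$.
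\end{theorem}
\begin{proof}
The weights are independent, so Lemma~\ref{lem:weight} gives $\E\prod_BZ_B^2\le(1+C/n)^n\le C$. The same bound holds for a product over any set of blocks. Given the plan and the weights, $\E F^2\le C$ by Proposition~\ref{prop:der}. This proves the second estimate.

For $0\le l\le n$, consider the plan whose last $l$ blocks are drawn by the scheme and whose other blocks are reference blocks. Let $T_l$ be the expectation of its value times the weights of the last $l$ blocks. Then $T_n=\E\,\mathcal{E}_n$, and $T_0$ is the value of the reference plan. Conditioning on the last $l$ blocks, Proposition~\ref{prop:block} and the bound on the weights give $|T_{l+1}-T_l|\le Cn^{-s-1}$. By Lemma~\ref{lem:reference}, $|T_0-\E f(O)|\le C\Delta^{\beta/2}\le Cn^{-s}$. Summation proves the first estimate.

Drawing the times, masses and weights costs $\mathcal{O}(n^{1+\nu})$. The spatial sampling draws $\mathcal{O}(P)$ points in total, since a sample with too many points is rejected before its positions are generated. Computing $\Lambda$, testing \eqref{eq:good} and running \eqref{eq:rec} take $\mathcal{O}(1)$ operations per pair of points. The total is $\mathcal{O}(P^2)=\mathcal{O}(n^\gamma)$.
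\end{proof}

\section{Complexity and non-smooth payoffs}

\begin{corollary}\label{cor:complexity}
Assume \textup{(H1)--(H4)}. For every $\delta>0$, the expectation $\E f(O)$ can be computed with root mean square error $\epsilon$ at cost $\mathcal{O}(\epsilon^{-2-\delta})$.
\end{corollary}
\begin{proof}
Take $s\ge\gamma/\delta$ and $n$ of order $\epsilon^{-1/s}$, and average $\mathcal{O}(\epsilon^{-2})$ independent copies of $\mathcal{E}_n$.
\end{proof}

\begin{remark}\label{rem:optimal}
The exponent $2$ is optimal if $J$ is unrestricted. Take \eqref{eq:she} with periodic boundary conditions, $b=0$ and $\sigma=1$. For distinct points $x_1,\dots,x_J$, the vector $O$ is a non-degenerate Gaussian. By Bakhvalov's theorem (see \cite{Novak}), every randomized algorithm using $\mathcal{N}$ values of $f$ has worst-case error at least of order $\mathcal{N}^{-1/2-k/J}$ on the unit ball of $\mathrm{C}^k$ functions supported in a cube. In Corollary~\ref{cor:complexity}, the number $k=2K+2$ of derivatives does not depend on $J$.
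\end{remark}

Since the order is arbitrary, we can afford to smooth a discontinuous payoff, provided the law of its argument is smooth. Let $O^1$ denote one scalar coordinate of $O$.

\begin{corollary}\label{cor:nonsmooth}
Assume \textup{(H1)--(H4)}. Suppose that the signed measure $\E[f(O);O^1\in\dd x]$ has a smooth density whose derivatives of all orders are integrable. Let $\chi\colon\R\to\R$ be bounded and measurable, and charge unit cost for evaluating its mollifications. Then, for every $\delta>0$, $\E[f(O)\chi(O^1)]$ can be computed with root mean square error $\epsilon$ at cost $\mathcal{O}(\epsilon^{-2-\delta})$.
\end{corollary}
\begin{proof}
Fix $s$ and put $k=2K+2$. Take a smooth compactly supported kernel with integral one whose moments of orders $1,\dots,k-1$ vanish. Let $\chi_\lambda$ be the mollification of $\chi$ with this kernel at scale $\lambda=\epsilon^{1/k}$. Moving the convolution to the density shows that replacing $\chi$ by $\chi_\lambda$ changes the expectation by $\mathcal{O}(\lambda^k)=\mathcal{O}(\epsilon)$.

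The functions $\chi_\lambda$ are uniformly bounded, and their derivatives of order at most $k$ are $\mathcal{O}(1/\epsilon)$. For the payoff $f(O)\chi_\lambda(O^1)$, Theorem~\ref{thm:main} thus gives bounded variance and bias $\mathcal{O}(\epsilon^{-1}n^{-s})$. Take $n$ of order $\epsilon^{-2/s}$ and $s\ge2\gamma/\delta$.
\end{proof}

\section{Application: the heat equation and the Heath-Jarrow-Morton equation}

\subsection{The stochastic heat and wave equations}
Consider \eqref{eq:she} with periodic, Neumann or Dirichlet boundary conditions. Let $b$ and $\sigma$ be smooth, with bounded derivatives of all orders $k\ge1$. This includes the parabolic Anderson model $\sigma(u)=u$. Let the initial value be H\"older continuous; in the periodic and Dirichlet cases, assume that it satisfies the boundary condition.

The mild form is \eqref{eq:spde} with $D=[0,1]$, Lebesgue measure $\pi$, and
\[
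c(r,x,y,u)=\mathsf{G}_r(x,y)\,(b(u),\sigma(u)),
\]
where $\mathsf{G}$ is the heat kernel. Let $\mathsf{G}^*=\mathsf{G}$ in the first two cases, and let $\mathsf{G}^*$ be the Neumann kernel in the Dirichlet case. Then $0\le\mathsf{G}_r\le\mathsf{G}_r^*\le Cr^{-1/2}$, and $\mathsf{G}^*_r(x,\cdot)$ is the density of a wrapped or reflected Gaussian. So (H1) and (H2) hold with $q=(1+\mathsf{G}^*)/2$ and $a=A=1/2$.

The eigenfunctions are uniformly bounded, and the eigenvalues $\lambda_k$ grow like $k^2$. Hence
\[
\|\mathsf{G}_{r'}(x,\cdot)-\mathsf{G}_r(x,\cdot)\|_{L^2}^2\le C\sum_ke^{-2\lambda_kr}\bigl(\lambda_k(r'-r)\bigr)^\beta\le C(r'-r)^\beta r^{-1/2-\beta},
\]
and (H3) holds for small $\beta$. Spatial averages $\int\varphi(x)u(t,x)\,\dd x$ with smooth compactly supported $\varphi$ can be appended as further components of $U$. We obtain the following.

\begin{corollary}
For the stochastic heat equation \eqref{eq:she} and smooth payoffs of finitely many point values and spatial averages as in \textup{(H4)}, the weighted scheme has bias $\mathcal{O}(n^{-s})$ at cost $\mathcal{O}(n^{26})$ per path, for any prescribed $s$. The total complexity is $\mathcal{O}(\epsilon^{-2-\delta})$ for every $\delta>0$.
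\end{corollary}

Here an evaluation of the heat kernel, a theta series, counts as one operation. The smoothness of densities required in Corollary~\ref{cor:nonsmooth} is studied for this equation in \cite{MN}.

For the wave equation on the circle, the Green function is a finite sum of indicators, and $\|\mathsf{G}_{r'}(x,\cdot)-\mathsf{G}_r(x,\cdot)\|_{L^2}^2\le C|r'-r|$. With H\"older continuous initial data, Theorem~\ref{thm:main} applies with $q=1$, $a=A=0$ and $\gamma=10$.

\subsection{HJM models with infinitely many factors}
Let $(D,\pi)$ index the factors, and let $\mathsf{r}_t(z)$ be the forward rate with time to maturity $z$. Let $Y_t=(\ell_1\mathsf{r}_t,\dots,\ell_{N-1}\mathsf{r}_t)$ be a vector of benchmarks, each a forward rate or a yield. The HJM equation reads
\begin{align*}
\dd\mathsf{r}_t(z)={}&\Bigl(\partial_z\mathsf{r}_t(z)+\int_D\Sigma(z,y,Y_t)\int_0^z\Sigma(z',y,Y_t)\,\dd z'\,\pi(\dd y)\Bigr)\dd t\\
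&+\int_D\Sigma(z,y,Y_t)\,W(\dd t,\dd y).
\end{align*}
Assume that $\Sigma(z,y,u)$ and all its derivatives in $u$ are bounded, that $\mathsf{r}_0$ is H\"older continuous, and that for some $\beta>0$,
\[
\int_D\sup_u|\Sigma(z,y,u)-\Sigma(z',y,u)|^2\,\pi(\dd y)\le C|z-z'|^\beta .
\]
This covers random fields with loadings such as $\varsigma(u)e^{-(z-y)}\mathbf{1}_{\{y\le z\}}$ on a bounded range of maturities. Countably many loadings $\Sigma_j$ with $|D_u^k\Sigma_j|\le C_k\lambda_j$ and $\sum_j\lambda_j^2=1$ are written in this form by taking $\pi(\{j\})=\lambda_j^2$ and $\Sigma=\Sigma_j/\lambda_j$. No rate of decay of the $\lambda_j$ is needed.

Let $I_t=\int_0^t\mathsf{r}_{t'}(0)\,\dd t'$ be the logarithm of the money market account. By the mild form of the equation and the stochastic Fubini theorem, $U=(Y,I)$ solves \eqref{eq:spde} with coefficients independent of $x$. The components of $\sigma(r,x,y,u)$ are $\ell_k\Sigma(r+\cdot,y,u)$ and $\int_0^r\Sigma(z,y,u)\,\dd z$, and those of $b$ are formed in the same way from the drift.

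These coefficients are bounded. Hence (H1)--(H3) hold with $q=1$ and $a=A=0$, and (H4) admits exponential growth. In particular, the discount factor $e^{-I_1}$ and bond prices need no truncation. Theorem~\ref{thm:main} gives every weak order with $\gamma=10$, although the curves need not be differentiable. A caplet is a multiple of $e^{-I_1}$ times a bounded function of one yield, so it is covered by Corollary~\ref{cor:nonsmooth} under the density hypothesis made there.

\section{Conclusions}
For equations of the form \eqref{eq:spde} with smooth Lipschitz coefficients, multiplicative space-time white noise limits neither the weak order nor the complexity exponent. Expectations can be computed at the cost of plain Monte Carlo integration, up to an arbitrarily small power of the accuracy.

The result is asymptotic. The exponent $\gamma$ is not optimized, the constants grow quickly with $s$, and we have made no numerical experiments. The weights are signed, so the scheme approximates expectations and does not produce unweighted samples of the solution. We have not treated coefficients that are merely Lipschitz, nor pointwise nonlinearities multiplying spatially correlated noise in higher dimensions.

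\appendix
\section{Auxiliary results}

\begin{lemma}\label{lem:ordered}
Let $\phi$ be smooth on $[0,\infty)^d$, let $m\in[0,\infty)^d$ and $K\ge0$. Then
\[
\phi(m)=\sum_{|\alpha|\le K}\frac{m^\alpha}{\alpha!}\partial^\alpha\phi(0)+\sum_{|\alpha|=K+1}\frac{m^\alpha}{\alpha!}\partial^\alpha\phi(m^{(\alpha)}),
\]
where $0\le m^{(\alpha)}\le m$, and $m^{(\alpha)}_i=0$ for $i>\min\supp\alpha$.
\end{lemma}
\begin{proof}
We use induction on $d$, simultaneously for all $K$; the case $d=0$ is trivial. Expand in the last variable to order $K$. The Lagrange remainder is the term with $\alpha=(0,\dots,0,K+1)$. For $k\le K$, apply the induction hypothesis with order $K-k$ to $\partial_d^k\phi(\cdot,0)$. Its remainder terms involve at least one derivative in the first $d-1$ variables, so appending the entry $k$ does not change the minimum of the support.
\end{proof}

\begin{lemma}\label{lem:reference}
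The value $\Psi$ of the reference plan satisfies $|\Psi-\E f(O)|\le C\Delta^{\beta/2}$.
\end{lemma}
\begin{proof}
By It\^o's isometry, (H2), (H3) and $a+\beta<1$,
\[
\sup_x\E|U(t',x)-U(t,x)|^2\le C|t'-t|^\beta .
\]
Realize the reference plan with $\xi_i=\Delta^{-1/2}W([t_i,t_{i+1})\times\cdot)$, and put $v_j:=\sup_x\E|U(t_j,x)-U_j(x)|^2$. For $i<j$ and $t\in[t_i,t_{i+1})$, change first the time argument of $c$ and then its state argument. This gives
\begin{multline*}
\int\E\bigl|c(t_j-t,x,y,U(t,y))-c(t_j-t_i,x,y,U_i(y))\bigr|^2\pi(\dd y)\\
\le C\Delta^\beta(t_j-t)^{-a-\beta}+C(t_j-t_i)^{-a}(\Delta^\beta+v_i).
\end{multline*}
Integrating in $t$ yields $v_j\le C\Delta^\beta+C\sum_{i<j}\Delta(t_j-t_i)^{-a}v_i$, so $v_L\le C\Delta^\beta$ by Lemma~\ref{lem:gronwall}. The claim follows from the Cauchy-Schwarz inequality, the growth of $Df$, and the moment bounds for $U$ and $U_L$. In the exponential case of (H4), the martingale part of $U(1,x)$ has bounded quadratic variation, so its exponential moments are finite as well.
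\end{proof}

\end{document}
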